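\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand\OO{\mathcal O}
\newcommand\II{\mathcal I}
\newcommand\JJ{\mathcal J}
\newcommand\PP{\mathcal P}
\newcommand\QQ{\mathcal Q}
\newcommand\DD{\mathcal D}
\newcommand\HH{\mathcal H}
\newcommand\MM{\mathcal M}
\newcommand\NN{\mathcal N}
\newcommand\RR{\mathcal R}
\newcommand\T{\mathsf T}
\newcommand\G{\mathsf G}
\newcommand\fa{\mathfrak a}
\newcommand\ot{\otimes}
\newcommand\Th{\Theta}
\newcommand\La{\Lambda}
\DeclareMathOperator\Sing{Sing}
\DeclareMathOperator\Stab{Stab}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\tr{tr}
\title{Generic vanishing and the Andreotti--Mayer locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
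\begin{abstract}
We show that a complex principally polarized abelian variety of dimension $g\geq4$, whose theta divisor is singular in dimension at least $g-4$, is a Jacobian or has a vanishing theta constant. This proves a conjecture of Beauville.
\end{abstract}
\maketitle

\section{Introduction}
Let $N_{g-4}\subset\mathcal A_g$ be the locus of complex principally polarized abelian varieties $(A,\Th)$ with $\dim\Sing\Th\geq g-4$. In \cite{AM}, Andreotti and Mayer obtain the following partial solution of the Schottky problem.

\begin{thm} For $g\geq4$, the closure of the locus of Jacobians is an irreducible component of $N_{g-4}$.
\end{thm}

One would like to know what separates the Jacobians from the other components. Recall that $(A,\Th)$, with $\Th$ symmetric, has a \emph{vanishing theta constant} if $\Th$ has positive even multiplicity at a $2$-torsion point. This condition defines a divisor $\theta_{\rm null}\subset\mathcal A_g$. Using Prym varieties, Beauville \cite{Be} showed that for $g=4,5$ all the other components lie in $\theta_{\rm null}$. So do the components that Debarre \cite{De} constructed in every dimension. Beauville's conjecture asserts that this is always the case (cf.\ \cite[Conjecture 3.15(1)]{GH}). To our knowledge it was open for every $g\geq6$. Our result is the following.

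\begin{thm}\label{main} Let $(A,\Th)$ be a complex principally polarized abelian variety of dimension $g\geq4$ without vanishing theta constant. If $\dim\Sing\Th\geq g-4$, then $(A,\Th)$ is the Jacobian of a smooth curve.
\end{thm}

Thus the condition of Andreotti and Mayer solves the Schottky problem on the complement of $\theta_{\rm null}$. Much of the proof is concerned with abelian subvarieties of $A$. Two examples show why they cannot be ignored.

\begin{ex}{\rm(\cite{De})} Suppose that $\Th$ restricts to polarizations of type $(1,\dots,1,2)$ on complementary abelian subvarieties $B,C$ of dimension at least $2$. On $B\times C$ its equation is $s_0t_0+s_1t_1$. It is singular along $s_0=s_1=t_0=t_1=0$, so $(A,\Th)\in N_{g-4}$.
\end{ex}

\begin{ex} If a curve of genus $g\geq5$ is a double cover of an elliptic curve $E$, then $\Sing\Th$ contains a translate of $E+W_{g-5}$. This has dimension $g-4$ and is fibered by elliptic curves.
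\end{ex}

The closest earlier result is the theorem of Meng and Popa \cite{MeP} and Huang and Jiang \cite{HJ}, building on work of Chen \cite{Ch}, that $\dim\Sing\Th=g-3$ only for hyperelliptic Jacobians. They consider an ideal $\II$ such that no topologically trivial twist of $\II(2\Th)$ has higher cohomology. They use the symmetry of second order theta functions to deduce generic vanishing for $\II(\Th)$. We use their theorems and this symmetry.

In dimension $g-4$, the relevant sheaf $\II(2\Th)$ satisfies only generic vanishing. The symmetry then produces a morphism in the derived category, supported on the cohomology jump loci (\S\ref{exch}). We analyze it by Hodge theory in \S\ref{hodge}. When its support does not move, the Fourier--Mukai transform of $\II(\Th)$ yields a surface, which for a Jacobian is the difference surface of the curve (\S\ref{finite}). Either the $\Gamma_{00}$ theorem of Grushevsky and Shatsila \cite{GS} applies to this surface, or the holomorphic Lefschetz formula gives a vanishing theta constant. Moving supports are excluded in \S\ref{conj}, using the results on base loci of \S\ref{base}. We note that \cite{Ch}, \cite{GS}, \cite{HJ} and \cite{MeP} are recent preprints. What we need from them is stated in Theorem \ref{known}.

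\subsection{Notation and conventions}
Unless otherwise stated, $\Th$ is symmetric and irreducible, with equation $\theta$. We put
$$\Th_a=\Th+a,\quad \theta_a(x)=\theta(x-a),\quad P_a=\OO(\Th_a-\Th),\quad \La_a=\OO(\Th+\Th_a).$$
For $Z\subset A$ closed, $Z^*=\{y\mid Z\subset\Th_y\}$. If $Z$ is irreducible, $\tilde Z$ is a resolution and $\Stab Z$ is the \emph{identity component} of its stabilizer. A form on $\tilde Z$ is \emph{constant} if it comes from an invariant form on $A$. A \emph{coset} is a translate of an abelian subvariety.

The letters $B,C$ always denote complementary abelian subvarieties, with quotient maps $\pi:A\to A/B$ and $\varpi:A\to A/C$. We put $b=\dim B$, $L=\Th|_B$ and $L'=\Th|_C$. The \emph{degree} of $B$ and of $C$ is $\delta=h^0(L)=h^0(L')$. The group $K=B\cap C$ has order $\delta^2$. Dividing $B$ by one half $K'$ of a symplectic decomposition of $K$ gives a principally polarized $(B_0,\Th_0)$, possibly decomposable, with a subgroup $K_0=K/K'$ of order $\delta$. The bundle $\varpi_*\OO(\Th)$ on $A/C=B_0/K_0$ is the direct image of $\OO(\Th_0)$. The ideal $\fa_C=(\theta_y)_{y\in C}$ comes from $A/C$. It corresponds on $B$ to the base ideal of $|L|$, and on $B_0$ to the ideal of $\bigcap_{k\in K_0}(\Th_0+k)$. For these facts see \cite{BL}.

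\section{Preliminaries}
\subsection{Fourier--Mukai functors}
Let $s:A\times A\to A$ be the sum. For $F\in D^b(A)$ put
$$\T F=Rp_{2*}\big(p_1^*F\ot(p_1-p_2)^*\OO(\Th)\big),\qquad \G F=Rs_*\big(F(\Th)\boxtimes\OO(\Th)\big).$$
Up to a line bundle, $\T F$ is the Fourier--Mukai transform \cite{Mu} of $F(\Th)$. Its derived fiber at $y$ is $R\Gamma(F(\Th_y))$. The derived fiber of $\G F$ at $a$ is $R\Gamma(F\ot\La_a)$. The K\"unneth formula gives
\begin{equation}\label{kun}
H^i(\G F\ot P_y)=H^i(F(\Th_y)),
\end{equation}
and a class $h$ on the right restricts to $h\,\theta_{a-y}$ in the fiber at $a$. One has $\T(\La_a^{-1})=\La_a[-g]$, so the projection formula gives
\begin{equation}\label{pars}
H^{i+g}(\T F\ot\La_a^{-1})=H^i(F\ot\La_a).
\end{equation}

\subsection{Generic vanishing}
We use Saito's theory \cite{Sa} freely, allowing twists by unitary local systems of rank one as in \cite{PPS}. The \emph{lowest piece} of a Hodge module is the first nonzero step of its Hodge filtration.

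\begin{thm}\label{gv} Let $f:X\to A$ be a morphism, with $X$ smooth and projective.
\begin{enumerate}
\item {\rm(\cite{GL}, \cite{Si})} Let $F$ be a direct summand of $Rf_*\Omega_X^p$. The locus where $H^i(F\ot P_a)\ne0$ is a finite union of torsion cosets. If $v\in T_aA=H^1(\OO_A)$ is tangent to none of those through $a$, then the complex $(H^\bullet(F\ot P_a),v\cup)$ is exact in degree $i$.
\item {\rm(\cite{Ko}, \cite{Ha} for $\PP=f_*\omega_X$; \cite{Sa}, \cite{PS}, \cite{PPS} in general)} Let $\PP$ be the lowest piece of a polarizable Hodge module with strict support $Z$. Then $R^i\pi_*\PP$ is zero or the lowest piece of such a module with strict support $\pi(Z)$. It is torsion free on $\pi(Z)$ and satisfies generic vanishing. In particular
$$H^i(\PP\ot P_a)=H^0(R^i\pi_*(\PP\ot P_a))$$
for all $a$ in a given coset of $C$, outside finitely many smaller cosets.
\item {\rm(\cite{EL})} If $\Stab Z=0$, then $h^0(\omega_{\tilde Z}\ot P_a)\geq\chi(\omega_{\tilde Z})>0$ for all $a$.
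\end{enumerate}
\end{thm}

The passage to summands in (1) follows from semicontinuity. We record a consequence of (3), obtained by applying it to a quotient of $Z$.
\begin{equation}\label{eigen}
\parbox{0.85\textwidth}{If $Z+u=Z$ and $u\notin\Stab Z$, then translation by $u$ has an eigenvalue $\ne1$ on $H^0(\omega_{\tilde Z})$. The corresponding forms are orthogonal to the constant forms.}
\end{equation}

\subsection{Theta divisors}
A subscheme $Z$ is a \emph{GV-subscheme} if, for all $i$, the locus where $H^i(\II_Z(\Th_y))\neq0$ has codimension at least $i$. ``Nondegenerate'' means geometrically nondegenerate. Such a $Z$ satisfies $\dim(Z+W)=\min(g,\dim Z+\dim W)$ for all $W$. Let $\Pi\subset H^0(2\Th)$ be spanned by $\theta^2$ and the sections $\wp_{uv}=\theta\,\partial_u\partial_v\theta-\partial_u\theta\,\partial_v\theta$. It has dimension $1+\binom{g+1}2$.

\begin{thm}\label{known} Let $\Th$ be irreducible.
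\begin{enumerate}
\item {\rm(\cite{EL})} $\Th$ has rational singularities, and multiplicity at most $c-1$ along any subvariety of codimension $c\geq2$ in $A$.
\item {\rm(\cite{MeP}, \cite{HJ})} If $\dim\Sing\Th=g-3$, then $A$ is a hyperelliptic Jacobian.
\item {\rm(\cite{MeP}, \cite{HJ})} If $\emptyset\ne Z\ne A$ and $H^i(\II_Z\ot\La_a)=0$ for all $a$ and all $i>0$, then $Z$ is an integral nondegenerate GV-subscheme.
\item {\rm(\cite{PP2}, \cite{Sc})} If $Z$ is a nondegenerate GV-subscheme, then so is $Z^*$, of dimension $g-1-\dim Z$. Moreover $Z^{**}=Z$, $(\T\II_Z)^\vee=\OO_{Z^*}$, and the vanishing in {\rm(3)} holds.
\item {\rm(\cite{Sc})} If $\Th=V+W$ with $V,W$ irreducible and $\dim V+\dim W=g-1$, then $V$ and $W$ are nondegenerate.
\item {\rm(\cite{GS})} If $g\geq4$ and $\theta_y\theta_{-y}\in\Pi$ for infinitely many $y$, then $A$ is a Jacobian.
\end{enumerate}
\end{thm}

\subsection{Vanishing theta constants}
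Let $F$ be a complex which is equivariant for $-1$. Let $\Tr F$ be the alternating trace on its cohomology, and $\tr_xF$ the alternating trace on its derived fiber at $x\in A[2]$. The holomorphic Lefschetz formula reads $\Tr F=2^{-g}\sum_x\tr_xF$. Moreover,
\begin{equation}\label{div}
2^r\mid\tr_xF\quad\text{if the support of $F$ has codimension at least $r$.}
\end{equation}
Indeed, tensoring with the Koszul complex of $g-r$ general linear coordinates at $x$ multiplies the trace by $2^{g-r}$. The result is supported at $x$, and $\tr_x\mathbb C_x=\pm2^g$.

For $y\in A[2]$, we linearize $\OO(\Th_y)$ so that $\theta_y$ is invariant. Suppose that $S=-S\subset\Th_y$, and that $\Th_y$ has odd multiplicity at every point of $S\cap A[2]$. Then $\Tr\OO_S(\Th_y)=-\Tr\OO_S(2\Th)$, that is,
\begin{equation}\label{lef}
\Tr\II_S(\Th_y)+\Tr\II_S(2\Th)=2^g+1.
\end{equation}

\begin{lem}\label{symgv} If there is a nondegenerate GV-subscheme $Z=-Z$ with $1\leq\dim Z\leq g-2$, then $A$ has a vanishing theta constant.
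\end{lem}
\begin{proof}
Suppose not, and put $Y=Z^*$ and $\chi_Z=\chi(\OO_Z(2\Th))$. By Theorem \ref{known}(4), all sections of $\OO_Z(2\Th)$ extend to $A$, and so are even. Hence $\Tr\OO_Z(2\Th)=\chi_Z>0$, and $Z$ meets $A[2]$. So does $Y$. For $y\in Y\cap A[2]$, (\ref{lef}) gives $\tr_y\T\II_Z=1+\chi_Z$, which is divisible by $4$ by (\ref{div}). In the same way $4\mid1+\chi_Y$. But (\ref{pars}) and duality give $\chi_Y=\chi(\II_Z(2\Th))=2^g-\chi_Z$, a contradiction.
\end{proof}

\begin{lem}\label{null} $A$ has a vanishing theta constant in each of the following cases.
\begin{enumerate}
\item $\delta=2$ and $\dim B,\dim C\geq2$.
\item $2K_0=0$, and a coset $x+K_0\subset\Th_0$ is stable under the central symmetry of $\Th_0$. Moreover, either this symmetry has no fixed point on the coset, or $\Th_0$ has even multiplicity at one of its points.
\end{enumerate}
\end{lem}
\begin{proof}
(1) (Cf.\ \cite{De}.) By the Lefschetz formula, there is a point of $B$ about which both sections of $L$ are odd, and similarly for $C$. About the sum of these points, $\theta=s_0t_0+s_1t_1$ is even and vanishes.

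(2) Let $F\subset\Th$ be the fiber of $\varpi$ over the image of $x$. It is symmetric. The hypothesis implies that the involution does not act by $-1$ on the fiber $H^0(F,\Th)$ of $\varpi_*\OO(\Th)$. If $\theta$ were odd at all fixed points on $F$, the trace would be $-2^{\dim F}$. Since $2K=0$, we have $h^0(F,\Th)\leq2^{\dim F}$, so the action would be $-1$.
\end{proof}

\section{The main construction}\label{exch}
Let $\II$ be the ideal of a subscheme $\emptyset\ne S\ne A$, and let $z\in S$. Restriction to $S\times\{z\}$ and to $\{z\}\times S$ gives two morphisms $\G\OO_S\to\OO_{S+z}(\Th_z)$. They agree on the vector bundle $\G\OO_A$, because every section of $\La_a$ is invariant under $x\mapsto a-x$. This is the symmetry used in \cite{MeP} and \cite{HJ}. Their difference therefore factors uniquely through a morphism
$$\kappa_z:\G\II[1]\longrightarrow\OO_{S+z}(\Th_z).$$
Write $\partial$ for the connecting maps of $0\to\II\to\OO_A\to\OO_S\to0$. Under (\ref{kun}),
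\begin{equation}\label{key}
\kappa_z(\partial h)=\theta_y(z)\,h-h(z)\,\theta_y\qquad\text{for }h\in H^i(S,\Th_y),
\end{equation}
where $h(z)=0$ if $i>0$.

Suppose that, for each $i\geq1$, we are given finitely many cosets covering the locus where $H^i(\II\ot\La_a)\neq0$. We call them the \emph{jumping cosets of degree $i$}. The sheaf $\HH^i(\G\II)$ is supported on them.

Let $Z\subset S$ be a subvariety, $C+\tau$ a coset, and $j=\dim\varpi(Z)$. Choose a rational map $p:A/C\dashrightarrow\mathbb A^j$ which is dominant on $\varpi(\tau-Z)$. For general $z\in Z$, the map $p\varpi$ is flat on $S$ over $p\varpi(\tau-z)$. Hence
\begin{equation}\label{depth}
\OO_{S+z}\text{ has depth at least $\dim\varpi(Z)$ along }C+\tau.
\end{equation}

\begin{lem}\label{slice} Let $Y$ be closed, and suppose that $\II(\Th_y)$ has no cohomology for $y\notin Y$. Then $\Th\subset S-Y$.
\end{lem}
\begin{proof}
Put $U=A\setminus Y$, so that $\theta(x-y)$ gives an isomorphism $\OO_U\to\T\OO_S|_U$. Let $\alpha\ne0$ and $h\in H^i(S,P_\alpha^{-1})$. In the cohomology of $S\times U$ we can then write
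$$h\,\theta(x-y-\alpha)=h'\,\theta(x-y),\qquad h'\in H^i(U,P_\alpha^{-1}).$$
If the lemma fails, there is $w\in\Th$ outside $S-Y$ and outside $\Th_\alpha$. Restricting to $\{(x,x-w)\}\subset S\times U$ gives $h=0$. So the Fourier--Mukai transform of $\OO_S$ is supported at the origin. By \cite{Mu}, $\OO_S$ is locally free on $A$, which is absurd.
\end{proof}

\begin{thm}\label{coarse} Let $Z\subset S$ be a subvariety. Suppose that $\dim\varpi(Z)\geq i$ for every jumping coset $C+\tau$ of degree $i$. Then $S-Z^*\supset\Th$.
\end{thm}
\begin{proof}
By (\ref{depth}), $\mathcal Ext^m(\HH^i(\G\II),\OO_{S+z})=0$ for $m<i$ and general $z\in Z$. Hence $\kappa_z=0$. By (\ref{key}), $\II(\Th_y)$ has no cohomology when $\theta_y(z)\ne0$. Apply Lemma \ref{slice}.
\end{proof}

The proof gives slightly more. If $\II(\Th_y)$ has cohomology only for $y\in Z^*$, then it has none for $y\notin Z^*$ and $\Th\subset S-Z^*$. When $S$ is invariant under translations we shall use this in the following form.

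\begin{prop}\label{invar} If $Z\subset S$ has $\Stab Z\ne0$ and $\dim Z=\dim S$, then some jumping coset of degree $i$ has $\dim\varpi(Z)\leq i-1$.
\end{prop}
\begin{proof}
Suppose not. The set $Z-Z^*\subset\Th$ is invariant under $\Stab Z$, so it is not all of $\Th$. Repeat the proof of Lemma \ref{slice} with $Y=Z^*$ and $w\notin Z-Z^*$, restricting to $x\in Z$. It shows that $H^i(S,P_\alpha)\to H^i(Z,P_\alpha)$ is zero for all $i$ and all $\alpha\neq0$. For $i=\dim Z$ this map is onto. By Theorem \ref{gv}(3), its target is nonzero whenever $P_\alpha$ comes from $A/\Stab Z$.
\end{proof}

\section{Base loci}\label{base}
In this section $A$ has no vanishing theta constant, $g\geq5$, and $\dim\Sing\Th\leq g-4$.

Let $C\ne0$ and $\fa=\fa_C$. On a log resolution $\mu$ of $\fa$, let $M$ be $\mu^*\Th$ minus the divisor of $\fa$. Then $2M$ is generated by the sections $\theta_y\theta_{-y}$, $y\in C$. The multiplier ideals $\JJ(\fa^t)$ are $C$-invariant. For $t<2$ they have no jumping cosets, by Nadel vanishing. So they are trivial by Proposition \ref{invar}, and \emph{$(A,\fa^2)$ is log canonical}.

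\begin{lem}\label{stein} Suppose that the cosupport $S$ of $\JJ(\fa^2)$ has codimension $c$, and let $Z$ be a component of codimension $c$. Then there is $C_1$ with $C\subset C_1\subset\Stab Z$ and the following property. On a resolution of a cyclic \'etale cover of a general coset of $B_1$, one has $H^{b_1-c+1}(\omega(2M))\ne0$.
\end{lem}
\begin{proof}
The sheaf $\JJ(\fa^2)(2\Th)=\mu_*\omega(2M)$ is a summand of the direct image of the canonical bundle of a double cover, so Theorem \ref{gv} applies. Its jump loci are $C$-invariant. By Proposition \ref{invar}, some component $C_1+\tau$, of degree $i$ and with $\tau$ torsion, has $\dim\varpi_1(Z)\leq i-1$. The $i$-th direct image under $\pi_1$ is nonzero and torsion free. So $H^i\neq0$ on a general fiber, and $i-1\leq b_1-c$. Since $\dim\varpi_1(Z)\geq b_1-c$, equality holds throughout, and $Z$ is $C_1$-invariant. Take the cover of the fiber which trivializes $P_\tau$.
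\end{proof}

On this coset the $\theta_y$, $y\in C$, are sections of one line bundle. Let $\phi$ be the Stein factorization of the rational map which they define on the cover, $X$ its image, and $M=\phi^*H$. By \cite{Ko}, $\dim X\leq c-1$, and in case of equality $H^0(\omega_X(2H))\ne0$.

\begin{prop}\label{divisor} Let $D\subset\Th$ be a prime divisor with $C=\Stab D\neq0$. Then $C$ is an elliptic curve of degree $2$, and $D$ is the whole zero locus of $\fa_C$.
\end{prop}
\begin{proof}
Apply Lemma \ref{stein} with $c=2$ and $Z=D$. It shows that $|L|$ is composed with a pencil. As $|L|$ has no fixed part, $L\equiv eN$ with $e\geq\delta-1$. As it has base points, $e=1$. So $\delta=2$, and $\dim C=1$ by Lemma \ref{null}(1).

Let $W\subset B$ be the base scheme of $|L|$, a complete intersection with $\omega_W=\OO_W(2L)$. It is reduced. Otherwise some member would be singular at each point of a component, and $\Sing\Th$ would have codimension $3$. Suppose that $W=W_1\cup W_2$, where $W_1=D\cap B$ and $W_2\ne\emptyset$ is the union of the other components. By the first paragraph, all components of $W$ have finite stabilizer. Define a $K$-invariant ideal by
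$$0\to\II_W(2L)\to\II(2L)\to\omega_{\tilde W_2}\to0,$$
where $\omega_{\tilde W_2}\subset\omega_W$ is the direct image. It induces a $C$-invariant ideal on $A$, whose cosupport is $D$ in codimension $2$.

The twists of $\II_W(2L)$ by nontrivial flat line bundles have no higher cohomology. So the jump loci are covered by cosets of $C$ and by cosets $C_1+\tau$, with $C_1\supsetneq C$, coming from $\omega_{\tilde W_2}$. The degree of one of the latter is at most the general fiber dimension of $\pi_1$ on a component of $W_2$. It is thus at most $b_1-1\leq\dim\varpi_1(D)$. A coset of $C$ has degree at most $b-2=\dim\varpi(D)$. Indeed, $H^{b-1}(\II(2L)\ot P)$ is dual to a space of sections of $P^{-1}|_W$ vanishing on $W_2$, and $H^0(W,P^{-1})=H^0(B,P^{-1})$. This contradicts Proposition \ref{invar}.
\end{proof}

\begin{prop}\label{rank} Suppose that $\dim C\geq2$ or $\delta\geq3$. Then the zero locus of $\fa_C$ has codimension at least $3$. At a general point of a component of codimension $3$, the differentials $d\theta_y$, $y\in C$, span a space of dimension at least $2$.
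\end{prop}
\begin{proof}
The first assertion follows from Proposition \ref{divisor}. If the second fails along $Z$, then $\JJ(\fa^2)$ vanishes on $Z$, and Lemma \ref{stein} applies with $c=3$. The base locus of $\phi$ has codimension $3$, so $X$ is a surface. Since $H^0(\omega_X(2H))\neq0$, we have $H^2\geq2$.

The intersection of two general members $G,G'$ of the linear system has $H^2$ components, which are closures of fibers of $\phi$. By monodromy they all contain the preimage of $Z$. Since $G\cap G'$ is log canonical, it has at most a node transversally to $Z$. So $H^2=2$, and the fibers contained in $G$ have varying tangent directions along $Z$. The exceptional curve of the blow-up of a surface in $G$ transversal to $Z$ then dominates $\phi(G)$, which is therefore rational. It follows that $(X,H)$ is a quadric surface.

If $X$ were smooth, its two rulings would give maps to $\mathbb P^1$ defined outside codimension $3$. These would be morphisms, and there would be no base points. So $X$ is a cone. No divisor maps to the vertex, because every divisor meets $G$ outside the base locus. The cyclic covering group fixes a ruling. The pullback of this ruling descends to a divisor $N$ with $\Th|_{B_1}\equiv2N$, so $|\Th|_{B_1}|$ is free. But it has base points, since $Z\subset\Th$ is $C_1$-invariant.
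\end{proof}

\begin{prop}\label{bpf} Let $Z\subset\Sing\Th$ be a subvariety of dimension $g-4$. Suppose that $B\cap\Stab Z$ is finite and that $|L|$ has a base point. Then $Z+B$ is not contained in a translate of $\Th$.
\end{prop}
\begin{proof}
Suppose it is. We have $b\geq2$, so $Z+B$ has codimension exactly $3$ by Proposition \ref{divisor}. A component $F$ of a general fiber of $Z\to\pi(Z)$ is then an ample divisor in a coset of $B$. Either $\theta$ or one of its first derivatives restricts to a nonzero section on this coset, vanishing on $F$. So $L\equiv F+N$ with $N$ effective.

Write $N=p^*\bar N$, with $p:B\to B/B_1$ and $\bar N$ ample. The bundle $p_*\OO(F)\ot\bar N$ is globally generated \cite{PP1}. Hence $|L|_{B_1}|$ has a base point, and $\dim B_1\geq2$. On $B_1$ we have $F\equiv L$. So for general $x\in Z$, the section $\theta$, which vanishes doubly along $F$, vanishes on $B_1+x$. Its first derivatives vanish on $F$, and so are proportional on $B_1+x$. This contradicts Proposition \ref{rank} for $\fa_{B_1}$ along $Z+B_1$.
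\end{proof}

\section{Ideals of Hodge theoretic origin}\label{hodge}
Let $g\geq5$ and $d=g-4$. We consider an isogeny $f:\tilde A\to A$ and a subvariety $D\subset\tilde A$ of codimension $r$, in one of two situations.
\begin{enumerate}
\item[(I)] $f$ is the identity, $D=\Th$, $\dim\Sing\Th=d$, and $A$ has no vanishing theta constant.
\item[(II)] $\deg f\geq2$, and $D$ is the intersection of two general members of $|f^*\Th|$. It has codimension $2$, is normal and log canonical, and its non-rational locus has dimension $d$.
\end{enumerate}
Let $\NN$ be the mixed Hodge module $\HH^r_D(\OO)/IC_D$.

In case (I), the Hodge ideal $I_1(\Th)$ satisfies the vanishing of Theorem \ref{known}(3) by \cite{MP1}. By Lemma \ref{symgv}, its cosupport is at most a point. So $\Th$ has minimal exponent at least $2$ elsewhere. It therefore has an ordinary double point transversally to each $d$-dimensional component of $\Sing\Th$ \cite{DM}. Let $\JJ(2\Th)$ be the step $F_1$ of the preimage of $IC_\Th$ in $\OO(*\Th)$; thus $\JJ$ is a weighted Hodge ideal of \cite{Ol}. The step $F_0$ is $\OO(\Th)$, and the lowest piece of $\NN$ is $(I_1(\Th)/\JJ)(2\Th)$. A lowest piece is annihilated by the ideal of its support. Hence $\JJ$ has finite colength in $\II:=\sqrt\JJ$. The zero locus $S$ of $\II$ lies in $\Sing\Th$ and contains its $d$-dimensional components. Generically along these, $\NN$ is the rank one local system of the rulings of the tangent cone.

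In case (II), let $\JJ$ be the multiplier ideal of the square of the base ideal of $|f^*\Th|$. Then $\JJ\omega_D$ is the direct image of $\omega_{\tilde D}$. As $D$ is Du Bois, the lowest piece of $\NN$ is $(\OO/\JJ)(2f^*\Th)$ (cf.\ \cite{MP2}). The ideal $\JJ$ descends to the ideal $\II$ of a reduced subscheme $S\subset\Th$. This subscheme is invariant under a group of translations of order $\deg f$.

In both cases $S$ is reduced, symmetric and of dimension $d$. Its components of dimension $d$ will be called \emph{large}.

\subsection{Jump loci}
Twist all Hodge modules by the unitary local system of $P_a$. For $i\geq1$, let $\MM^i$ be the kernel of the Gysin map
$$\HH^i(\pi f)_+IC_D\longrightarrow\HH^{i+r}(\pi f)_+\OO .$$
The Gysin maps are onto for $i\geq0$, by hard Lefschetz. For $i\geq1$ the target equals $\HH^i(\pi f)_+\HH^r_D(\OO)$, by Artin vanishing. So $\MM^i$ is a quotient of $\HH^{i-1}(\pi f)_+\NN$. As it is pure, it is already a quotient of $\HH^{i-1}(\pi f)_+\NN_1$. Here $\NN_1\subset\NN$ is the part of weight one more than $IC_D$. By strictness, the first step of the Hodge filtration of $\MM^i$ which can be nonzero is
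$$\RR^i=R^i\pi_*(f_*\JJ\ot\La_a).$$
Take $B=A$ and apply Theorem \ref{gv}(1) to $\tilde D$. The locus where $H^i(f_*\JJ\ot\La_a)\ne0$ is a finite union of torsion cosets. We take its components as the jumping cosets of $\II$. We obtain the following two facts.
\begin{enumerate}
\item[(H1)] If $i\geq2$ and $v\ne0$ is tangent to no jumping coset of degree $i$ through $a$, then $(H^\bullet(\II\ot\La_a),v\cup)$ is exact in degree $i$.
\item[(H2)] There are finitely many maps $\PP\to\OO_S$ such that $\bigoplus H^{i-1}(\PP\ot\La_a)\to H^i(\II\ot\La_a)$ is onto for all $i\geq1$ and all $a$. Each $\PP(2\Th)$ is the lowest piece of a simple Hodge module whose support is a component of $S$.
\end{enumerate}
For (H1), note that the target of the Gysin map is an exact Koszul complex. The sheaves $\PP$ come from the simple summands of $f_+\NN_1$, and we include their twists by the line bundles killed by $f^*$. We call them the \emph{pure sheaves}. The maps $R^{i-1}\pi_*(\PP\ot\La_a)\to\RR^i$ underlie morphisms of pure Hodge modules.

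\begin{prop}\label{bound} If $i\geq1$ and $\RR^i\ne0$, then $i\leq b-3$, except that in case {\rm(I)} one may have $i=b-2$. In that event $\delta\geq8$, and every simple summand of $\MM^i$ contributing to $\RR^i$ is supported on a divisor $T\subset A/B$. Moreover, the large components lying over $T$ cut on a general fiber a cycle of $L$-degree $\nu\,b!$, where $\nu\geq2$, and $\nu\geq4$ if $b\geq4$.
\end{prop}
\begin{proof}
On a general fiber of $\pi$, the dimension of $S$ is at most $b-4$. So $\RR^i$ is torsion for $i\geq b-2$. In case (II) it is contained in a higher direct image of $\omega_{\tilde D}\ot P_a$. Since $D$ is either dominant or generically finite over $A/B$, it vanishes.

In case (I), consider such a summand with $i\geq b-2$ and support $T$ of codimension $k\geq1$. Restrict to a transversal slice at a general $c\in T$, and put $n=b+k-1$. Let $G$ be the fiber of $\Th$ over $c$. The summand gives a nonzero class of type $(n-1,i+1)$ in $H^i(G,IC_\Th)$, killed by the Gysin map. By duality, the weight graded pieces of $\ker(\mathbb Q_\Th[n]\to IC_\Th)$ are positive Tate twists of those of $\NN$. So their cohomology on $G$ has $F^{n-1}=0$, and the class comes from $H^{n+i}(G)$. Therefore $n-1$ and $i+1$ are at most $\dim G$.

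If $k\geq2$, this forces $k=2$, $b\geq2$ and $\pi^{-1}(T)\subset\Th$, against Proposition \ref{divisor}. So $k=1$, $i=b-2$, and the class has top degree. Hence $G$ becomes reducible on a cyclic \'etale cover of $B$.

The components of $G$ are ample. Otherwise one of them would sweep out a divisor of $\Th$ over $T$, invariant under some nonzero $E\subset B$. By Proposition \ref{divisor}, $E$ is an elliptic curve and the class of this divisor is the square of an ample class on $A/E$. As $b\geq3$, it would meet every fiber of $\pi$.

On the cover, and near $c$, write $\theta=s_1s_2+ws_3$. Here $w$ is an equation of $T$, and $s_1$ defines a component of the fiber. The locus $s_1=s_2=s_3=w=0$ lies in the singular locus. So it has codimension $4$, and it is generically reduced because the double points are ordinary. Now mixed intersection numbers of ample classes on $B$ are at least $b!$. If $G$ is reducible, this gives $\delta\geq2^b$ and $\nu\geq2^{b-2}$.

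If $G$ is irreducible, we may choose the cover, of degree $m\geq2$, so that it has $m$ components, permuted freely. Let $\chi$ be the Euler characteristic of the line bundle of one of them. Counting pairs of components gives
$$\delta=m^{b-1}\chi,\qquad\nu\geq\tfrac12(m-1)m^{b-2}\chi.$$
It remains to exclude $m=2$, $\chi=1$. In that case $L$ is even on a sublattice of index $2$. So $K$ needs at least $2b-2\geq4$ generators, and $\dim C\geq2$. Only finitely many members of $|L|$ arise in this way. Hence the map $C\dashrightarrow|L|$ defined by $|L'|$ contracts a divisor to a point. This is impossible, as the base locus of $|L'|$ has codimension at least $3$ by Proposition \ref{rank}.
\end{proof}

\subsection{The support of $\kappa_z$}
We now assume:
\begin{equation}\label{hyp}
\dim\varpi(Z)\geq i-1\text{ for all large $Z$ and all jumping cosets $C+\tau$ of degree $i$.}
\end{equation}
This is automatic in case (II). Let $Z$ be large and $z\in Z$ general. By (\ref{depth}), the sheaves $\mathcal Ext^m(\G\II[1],\OO_{S+z})$ vanish for $m<0$. So $\kappa_z$ is a section of $\mathcal Ext^0$. Write its support as $F+z$, with $F\subset S$.

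Let $z'$ be a general point of a component of $F$, and $a=z+z'$. The construction is algebraic in $z$. Let $C+\tau$ be the smallest coset containing $a$ as $(z,z')$ varies. We call it an \emph{essential coset} for $Z$, and put $j=\dim\varpi(Z)$. We may assume that $a$ avoids any finitely many given smaller cosets.

\begin{prop}\label{local} The point $z'$ is a general point of a component $Z'$ of $S$ with $\varpi(Z')=\varpi(\tau-Z)$. Let $t\in\bigwedge^jT_{z'}Z'\subset H^j(\OO_A)$ be a general decomposable vector.
\begin{enumerate}
\item The map $t\,\cup:H^1(\II\ot\La_a)\to H^{j+1}(\II\ot\La_a)$ is onto.
\item There is a linear form $\psi\ne0$ on $H^{j+1}(\II\ot\La_a)$ such that
\begin{equation}\label{star}
\sigma(z')-\sigma(z)=\psi(t\cup\partial\sigma)\qquad\text{for all }\sigma\in H^0(S,\La_a).
\end{equation}
\item Let $j_0$ be the least $j$ occurring for $Z$, and $h\in H^i(S,\Th_y)$. If $i<j_0$, then $\kappa_z(\partial h)=0$. If $i=j_0$, then $\kappa_z(\partial h)$ comes from a class in $H^{j_0}_F(S,\Th_y)$. This class is determined by its germs along the components of $F$ with $j=j_0$. Its germ at $z'$ is $\psi(\partial(h\,\theta_{a-y}))$ times the local fundamental class of $F$.
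\end{enumerate}
\end{prop}
\begin{proof}
Let $(R,\mathfrak m)$ be the local ring of $S+z$ at the generic point of the component, and $G=\G\II[1]\ot^LR$. The germ of $\kappa_z$ is a nonzero element of
$$H^0_{\mathfrak m}{\rm Hom}(G,R)={\rm Hom}(G,R\Gamma_{\mathfrak m}R).$$
So ${\rm depth}\,R\leq i-1$ for some jumping coset $C_1+\tau_1$ of degree $i$ containing the component. By (\ref{depth}) and (\ref{hyp}), ${\rm depth}\,R=i-1=\dim\varpi_1(Z)$. Our point is thus an associated point of a general fiber of the flat map used for (\ref{depth}). That fiber is reduced. So $z'$ is general in a component $Z'$, our component of $F$ is a component of a fiber of $\varpi_1|_{Z'}$, and $R$ is regular. The points $z,z'$ move independently in their fibers of $\varpi_1$. Hence these fibers are contracted by $\varpi$, and $\dim R=j$.

(1) Let $V$ be the $j$-dimensional space defined by $t$. A jumping coset of degree $i$ through $a$ contains $C+\tau$. By (\ref{hyp}) and generic smoothness, its tangent space meets $V$ in codimension at least $i-1$. In particular $i\leq j+1$. For $j\geq1$ consider, as in \cite{LP}, the complex on $\mathbb P(V)$ with terms
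$$H^i(\II\ot\La_a)\ot\OO(i-j-1),\qquad1\leq i\leq j+1.$$
By (H1), its $i$-th cohomology sheaf is supported in dimension at most $j-i$. So its hypercohomology vanishes in degree $j+1$. This group is the cokernel of $t\,\cup$.

(2) Replace $R$ by the local ring of a transversal slice at $a$ with tangent space $V$. The linear part of the minimal complex of $G$ is given by cup product. By (1), the map $H^j(\II\ot\La_a)\to V^*\ot H^{j+1}(\II\ot\La_a)$ is onto: use the products of $j-1$ vectors of a basis of $V$. So $\mathfrak m$ kills the top cohomology $H^j(G)$, which equals $H^{j+1}(\II\ot\La_a)$. Since $R\Gamma_{\mathfrak m}R$ is an injective module in degree $j$, the germ of $\kappa_z$ is a composition
$$G\to H^j(G)[-j]\xrightarrow{\ \psi\ }\mathbb C[-j]\to R,$$
where the last map is the fundamental class. On derived fibers this is a map of $\bigwedge V$-modules, so in degree $0$ it is $\psi\circ(t\,\cup)$. By the definition of $\kappa_z$, it sends $\partial\sigma$ to $\sigma(z')-\sigma(z)$.

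(3) The morphism $\kappa_z$ lifts to local cohomology along $F+z$, where the depth is at least $j_0$. By the first paragraph, the points of $F$ of depth $j_0$ are generic points of components. The formula for the germs follows from the proof of (2).
\end{proof}

We say that a pure sheaf $\PP$ \emph{carries} $\psi$ if $\psi$ is nonzero on the image of $H^j(\PP\ot\La_a)$. By (H2) and Proposition \ref{local}, \emph{$\psi$ is carried by a pure sheaf supported on $Z$ or on $Z'$}. By Proposition \ref{bound}, either $j=b-4$ and $C\subset\Stab Z$, or we are in case (I) and $j=b-3$.

\begin{lem}\label{kunneth} Suppose that $C\ne0$, $j=b-4$, and $\RR^i=0$ for $i>j+1$. Let $\PP$, supported on $Z$ or $Z'$, carry $\psi$.
\begin{enumerate}
\item The pullback of $\PP\ot\La_\tau$ to $B\times C$ has a summand $\omega_{\tilde Z_1}\boxtimes\QQ$, with $\dim Z_1=j$ and $\chi(\QQ)>0$.
\item Suppose that $H^q(\QQ\ot L'^{-1}\ot P)\ne0$ for some $P\in{\rm Pic}^0(C)$. Then, after replacing $\PP$ by one of its twists, the map
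$$H^{j+q}(\PP(\Th_y))\longrightarrow H^{j+q+1}(\II(\Th_y))$$
is nonzero for general $y$ in some coset of $B$. In case {\rm(I)} we assume here that $j\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
Work on $B\times C$, with second projection $p$. By Theorem \ref{gv}(2), some simple summand of the pulled back Hodge module has a nonzero $R^jp_*$ mapping nontrivially to $\RR^{j+1}$, with sections for general twists. The fibers of its support over $C$ have dimension at least $j$, and its image in $B$ has dimension $j$. So the support is a product $Z_1\times T$. A nonzero top direct image means that the local system has invariants on the fibers. As it is simple, it comes from $T$. This gives (1).

By semisimplicity, $\QQ$ is a direct summand of the pullback of $\RR^{j+1}$. By Grothendieck duality, the projection onto it gives a morphism from the pullback of $f_*\JJ\ot\La_\tau[1]$ to $\OO_B\boxtimes\QQ[b-j]$. Its restriction to $\omega_{\tilde Z_1}\boxtimes\QQ$ is the product of the trace map with the identity. Now twist by $L_y^{-1}\boxtimes(L'^{-1}\ot P)$, where $L_y$ is a general translate of $L$. The map $H^j(\omega_{\tilde Z_1}\ot L_y^{-1})\to H^b(L_y^{-1})$ is dual to restriction of sections to $Z_1$, so it is nonzero. The K\"unneth formula gives (2), after decomposing under the finite covering groups.
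\end{proof}

By \cite{Mu}, the hypothesis of (2) always holds for some $q$.

\section{The dual surface}\label{finite}
\begin{thm}\label{surface} Assume (\ref{hyp}), and that all essential cosets are points. Assume that some large component $Z$ has $\Stab Z=0$, or that $\Stab Z$ is an elliptic curve of degree $2$ and $d\geq2$. Then there are $\tau\in A$ and a triangle
$$\II'\to\II\to\La_\tau^{-1}[3]$$
such that, for a subscheme $Y$ of dimension $2$,
$$(\T\II')^\vee=\OO_Y,\qquad\T\II'=\La_\tau|_Y[2-g].$$
Moreover $[S]=\Th^4/12$, $\chi(\II(2\Th))=g^2-g+2$, and $H^i(\II'\ot\La_a)=0$ for all $a$ and all $i>0$.
\end{thm}
\begin{proof}
Let $Y$ be the set of $y$ such that $\Th_y$ contains all large components. By (\ref{key}) and Proposition \ref{local}(3), $\T\II$ is a vector bundle in degree $d+1$ outside $Y$.

\emph{Step 1: the top cohomology.} Fix a general $z\in Z$, with essential points $\tau_k$, components $Z_k=\tau_k-Z$ and forms $\psi_k$. We view $\psi_k$ as a section of $\omega_S\ot\La_{\tau_k}^{-1}$. Then $\varphi_k=\psi_k\theta_{\tau_k-y}$ is a linear form on $H^d(S,\Th_y)$. If $\gamma_k$ is the class of the point $\tau_k-z$, we have
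\begin{equation}\label{sum}
\theta_y(z)\,h=\sum_k\varphi_k(h)\gamma_k.
\end{equation}
So the $\varphi_k$ span the dual space when $\theta_y(z)\neq0$.

Suppose that $\psi_k$ is nonzero on a component $W$, and let $\PP$ be a pure sheaf with nonzero image supported on $W$. Then $H^d(\PP\ot\La_{\tau_k})\neq0$, so $\PP\ot\La_{\tau_k}=\omega_{\tilde W}$. For a $d$-form $\sigma$ on $\tilde W$, the right side of (\ref{star}) is a nonzero multiple of $\int\sigma\wedge t$. Take for $\sigma$ the constant form $\bar t$. We see that, among the translates of $\pm Z$, the section $\psi_k$ can be nonzero only on $Z$ and $Z_k$. It is nonzero on at least one of the two.

If $\psi_l$ vanishes on $Z_l$, applying $\varphi_l$ to (\ref{sum}) shows that it is a combination of the $\varphi_k$ with $Z_k=Z$. We discard such indices $l$. The remaining $\varphi_k$ still span.

Suppose that $Z_k=Z_l$ for two remaining indices, and put $u=\tau_k-\tau_l$. Then $Z+u=Z$, and $P_u$ is trivial on $\tilde Z_k$. We claim that $u\in\Stab Z$. Otherwise, by (\ref{eigen}), $u$ acts nontrivially on the space $U$ of $d$-forms on $\tilde Z_k$ orthogonal to the constant ones. On $U$ the right side of (\ref{star}) vanishes. If $Z_k\neq Z$, this gives $U=0$. If $Z_k=Z$, it gives $\sigma=e_k\,\iota_k^*\sigma$ for $\sigma\in U$, where $\iota_k(x)=\tau_k-x$ and $e_k$ is a rational function. As $\iota_k^*U=U$, the function $e_k$ is a constant $\pm1$. The same relation fails for the constant form $\bar t$, so $e_k=-(-1)^d=e_l$. Thus $\iota_k^*=\iota_l^*$ on $U$, a contradiction.

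We claim that the $\varphi_k$ are independent for $y$ outside a closed set which contains no translate of $\Th$. Restrict a relation first to the $Z_k\neq Z$, and then to $Z$. This reduces us to indices with the same $Z_k$. If there is only one, it suffices that $y\notin Z^*$. If there are several, then $C=\Stab Z$ is elliptic, $Z_k=Z_1+C$ with $Z_1\subset B$, and the $\tau_k$ differ by elements of $C[2]=K$. On $B\times C$, the sections $\theta_{\tau_k-y}$ are then part of a basis of a translate of $H^0(L)\ot H^0(L')$. They stay independent on $Z_1\times C$ unless $Z_1$ lies in a member of the translated pencil. As $\dim Z_1>0$, this is a proper closed condition on $y$, and it is $C$-invariant. The claim follows.

By Serre duality the $\psi_k$, say $m$ in number, give a triangle
$$\II'\to\II\to\textstyle\bigoplus_k\La_{\tau_k}^{-1}[3].$$
Outside $Y$, the map $\HH^{d+1}(\T\II)\to\bigoplus\La_{\tau_k}$ is a map of vector bundles. We have shown that it is bijective in codimension $1$, so it is bijective. Thus $\DD=\T\II'$ is supported on $Y$. It is a perfect complex of amplitude $[0,g-2]$.

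\emph{Step 2: $m\geq1$.} Otherwise $\Th\subset S-Y$ by Lemma \ref{slice}. In fact the proof of that lemma, restricted to the union $S_d$ of the large components as in Proposition \ref{invar}, gives $\Th=S_d-Y$. In case (II) this is impossible, as $S_d$ is invariant under a nonzero translation. In case (I), cutting $Y$ down if necessary, we get $\Th=W-Y_1$ with $W$ large and $\dim Y_1=3$. By Theorem \ref{known}(5), $W$ is nondegenerate, so $\dim Y=3$. As $\II(\Th_y)$ has no cohomology above degree $g-3$, $S$ is a nondegenerate GV-subscheme. This contradicts Lemma \ref{symgv}.

\emph{Step 3: $\dim Y\leq2$.} Put $\tau=\tau_1$. The form $\varphi_1$ vanishes for $y\in\tau-Y$. So $\tau-Y\subset Y$, hence $\tau-Y=Y$, and $\HH^{g-2}(\DD)$ surjects onto $\La_\tau|_Y$. Let $Y_1$ be a component of maximal dimension $n$, suppose $n\geq3$, and put $B=\Stab Y_1$. By (\ref{pars}) there is a surjection
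$$H^{n-2}(\II'\ot\La_a)=H^{g-2+n}(\DD\ot\La_a^{-1})\longrightarrow H^n(Y_1,P_{\tau-a}).$$
The target is nonzero for all $a\in C+\tau$, by Theorem \ref{gv}(3). Hence $\RR^{n-2}\ne0$. Since $n\geq b$, Proposition \ref{bound} shows that $Y_1$ is a coset of $B$, and that some large component $W$ maps onto a divisor in $A/B$. Then $W-Y_1$ is a $B$-invariant divisor of $A$ contained in $\Th$, which is absurd.

\emph{Step 4.} We finish as in \cite{PP2}. The support of $\DD$ has codimension at least its amplitude. By the acyclicity lemma, $\DD[g-2]$ and $\DD^\vee$ are Cohen--Macaulay sheaves of dimension $2$, or zero. The second is a quotient of $(\T\OO_A)^\vee=\OO_A$, and it is nonzero because $S\subset\Th$. Call it $\OO_Y$; its support is the set $Y$, by Step 3.

By Riemann--Roch for the Fourier--Mukai transform,
$${\rm ch}(\II'(\Th))=e^{\Th}+m\,e^{-\Th}-{\rm ch}\,\OO_S(\Th)$$
vanishes in codimension at least $3$. Codimension $3$ gives $m=1$, and codimension $4$ gives $[S]=\Th^4/12$. So the Chern character is $2+\Th^2$, and $\chi(\II(2\Th))=2+g(g-1)$. The sheaf $\DD[g-2]$ is a quotient of $\La_\tau$ with the same annihilator as $\OO_Y$, so it is $\La_\tau|_Y$. The last assertion follows from (\ref{pars}).
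\end{proof}

It follows that $H^i(\II\ot\La_a)=H^{i+3}(P_{a-\tau})$ for all $i>0$. So $\tau$ is unique, and so is the morphism $\II\to\La_\tau^{-1}[3]$ up to a scalar. Since $S$ is symmetric, $2\tau=0$.

\begin{prop}\label{tau} Keep the hypotheses of Theorem \ref{surface}.
\begin{enumerate}
\item If $\tau\ne0$, then $\Th$ has even multiplicity at a point of $S\cap A[2]$.
\item If $\tau=0$ and $S\subset\Sing\Th$, then $A$ is a Jacobian.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Linearize $\La_\tau^{-1}$ so that the triangle is equivariant. Put $\varepsilon=\Tr\La_\tau^{-1}(\Th)=\pm1$ and $\lambda=\tr_0\T\II'$. The two formulas of Theorem \ref{surface} give $\lambda=\tr_0\OO_Y$ and $\lambda=\varepsilon\tr_0\OO_Y$. The sheaf $\II(2\Th)$ has no higher cohomology, and its sections are even. If (1) fails, (\ref{lef}) becomes
$$\lambda-\varepsilon+g^2-g+2=2^g+1.$$
If $\varepsilon=-1$, then $\lambda=0$ and $g^2-g+2=2^g$. If $\varepsilon=1$, then $2^{g-2}\mid g(g-1)$ by (\ref{div}). Both are impossible for $g\geq5$.

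(2) Let $\Pi'$ be the kernel of $\rho:H^0(\II(2\Th))\to H^3(\OO_A)$. The complex $\II'(2\Th)$ has $h^{-2}=1$, $h^{-1}=g$ and no cohomology in positive degrees. So $h^0=g^2+1$, and
$$\dim\Pi'=g^2+1-h^2(\OO_A)=1+\tbinom{g+1}2.$$
The morphism $\II\to\OO(-2\Th)[3]$ vanishes on $\OO(-\Th_y)$ for $y\in Y$, since $H^3$ of a negative line bundle is zero. So $\theta_y\theta_{-y}\in\Pi'$ for $y\in Y$, and in particular $\theta^2\in\Pi'$.

The sections $(\theta\,\partial_u\theta_{sv}-\theta_{sv}\partial_u\theta)/s$ of $\II\ot\La_{sv}$ tend to $-\wp_{uv}$ as $s\to0$. Hence $v\cup\rho(\wp_{uv})=0$. The expression $w\cup\rho(\wp_{uv})$ is thus symmetric in $u,v$ and alternating in $v,w$, so it vanishes. Therefore $\rho(\wp_{uv})=0$. We conclude that $\Pi=\Pi'$, and Theorem \ref{known}(6) applies.
\end{proof}

\section{A conjecture of Beauville}\label{conj}
We first record what we need in dimension four.

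\begin{lem}\label{four} If $g=4$ and $\Th$ has a singular point $x$ with $2x\neq0$, then $A$ is a Jacobian.
\end{lem}
\begin{proof}
(Cf.\ \cite{Be}.) The Kummer map is an immersion at $x$. So the sections of $2\Th$ singular at $x$ form a space of dimension $11$. It contains $\Pi$, and therefore equals $\Pi$. It also contains $\theta_y\theta_{-y}$ for all $y\in\Th_x\cap\Th_{-x}$. Apply Theorem \ref{known}(6).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Be} we may assume $g\geq5$. Suppose that there is a counterexample. Choose one whose moduli point has maximal transcendence degree over $\mathbb Q$. Products have vanishing theta constants, so $\Th$ is irreducible. By Theorem \ref{known}(1),(2), $\dim\Sing\Th=d$. Thus \S\ref{base} applies, and we are in case (I).

In Steps 1 and 2, $Z$ is a large component with $C=\Stab Z\neq0$. Let $Z_0\subset B_0$ be a component of the preimage of $\varpi(Z)$. It has codimension $4$ and $\Stab Z_0=0$. All the divisors $\Th_0+k$, $k\in K_0$, are singular along $Z_0$, and one of them has multiplicity exactly $2$.

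\smallskip
\emph{Step 1: $\Th_0$ is irreducible and $b\geq5$.} Suppose that $B_0$ is a product of at least two indecomposable factors $(A_i,\Th_i)$. Let $Z_i$ and $K_i$ be the images of $Z_0$ and $K_0$ in $A_i$. We have $K_i\ne0$, since $|L|$ has no fixed part. Let $c_i$ be the codimension of $Z_i$, and $m_i$ the average multiplicity along $Z_i$ of the $\Th_i+k$, $k\in K_i$. Then $\sum c_i\leq4$ and $\sum m_i\geq2$. Also $c_i\leq3$, because $\Stab Z_0=0$.

If $c_i=1$, then $m_i\leq1/|K_i|$. If $c_i=2$, then $m_i<1$ by Theorem \ref{known}(1) and Proposition \ref{divisor}. If $c_i=3$, then $m_i\leq1+1/|K_i|$ by Theorem \ref{known}(1),(2). Here we use that the singular locus of a hyperelliptic theta divisor is irreducible and preserved by no nonzero translation. It follows that $m_i=c_i/2$ for all $i$, that $Z_0=\prod Z_i$, and that all $|K_i|=2$. The abelian subvariety of $B$ lying over $A_i$ has degree $|K_i|$. By Lemma \ref{null}(1), all $A_i$ are elliptic curves. Then $Z_0+K_0$ consists of centers of symmetry of $\Th_0$, against Lemma \ref{null}(2).

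So $\Th_0$ is irreducible, and we choose the origin of $B_0$ to make it symmetric. Suppose $b=4$, so that $Z_0=\{x\}$. By Lemma \ref{null}(2), some point of $x+K_0$ is not $2$-torsion. By Lemma \ref{four}, $B_0$ is a Jacobian. If it is not hyperelliptic, then $x+K_0=\Sing\Th_0=\{x,-x\}$, again against Lemma \ref{null}(2). If it is hyperelliptic, $\Sing\Th_0$ is the curve. For $p\in x+K_0$ and $0\neq k\in K_0$, the relation $2p=(p+k)+(p-k)$ shows that $p$ is a Weierstrass point. So all points of $x+K_0$ are $2$-torsion, a contradiction.

\smallskip
\emph{Step 2: $C$ is an elliptic curve of degree $2$, and some large component is not $C$-invariant.} Let $D\subset B$ be the intersection of two general members of $|L|$. We claim that $D$ is not normal. If it is, then $B\to B_0$ is in case (II), by the beginning of \S\ref{base}. The $Z_0+k$ are large components, and their essential cosets are points.

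Suppose that some large component in $B_0$ has an essential coset $C_1+\tau$ with $C_1\ne0$. Lemma \ref{kunneth} gives a pure sheaf $\PP$ and, for general $y$ in a coset of $B_1$, a class $h$ coming from $\PP(\Th_{0,y})$ with $\partial h\neq0$. No sheaf $\PP\ot\La_a$ has cohomology in degree $b-4$. Otherwise $\PP(2\Th_0)$ would be a flat twist of the canonical sheaf of a $C_1$-invariant variety, against $\chi(\QQ)>0$. By Proposition \ref{local}(3), $\kappa_z(\partial h)=0$ for general $z\in Z_0+k$. Applying $\partial$ to (\ref{key}), we get $z\in\Th_{0,y}$.

Let $B_2\subset B$ be the abelian subvariety lying over $B_1$. We have shown that $Z+B_2$ lies in a translate of $\Th$. On the other hand, the $C_1$-invariant component lies in the base locus. So $\Th$ contains a coset of the complement of $B_2$, and $|\Th|_{B_2}|$ has a base point. This contradicts Proposition \ref{bpf}.

Theorem \ref{surface} therefore applies on $B_0$. The class $\Th_0^4/12$ is that of a $K_0$-invariant cycle, so it comes from an integral class on $B_0/K_0$. If $L$ has type $(d_1,\dots,d_b)$, the coefficients of that class are the numbers $2/(d_id_jd_kd_l)$. Hence $\delta=2$. Write $K_0=\{0,k\}$.

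We can choose $K'$ so that $\tau\ne0$. Indeed, if $\tau=0$, then $H^{b-4}(\omega_D/\JJ\omega_D)$ has dimension one. The group $K=(\mathbb Z/2)^2$ acts on it by a character. Replace $K'$ by a subgroup of order $2$ in the kernel of this character. As $\omega_{D/K'}=\La_k|_{D/K'}$, we then have $\tau=k$. Now Proposition \ref{tau}(1) and Lemma \ref{null}(2) give a vanishing theta constant on $A$. This proves the claim.

By Proposition \ref{rank} and Bertini's theorem, $\dim C=1$ and $\delta=2$. At each point of $\Sing D$, which has dimension at least $b-3$, some member of $|L|$ is singular. So $\varpi(\Sing\Th)$ has dimension at least $b-3$, and Step 2 follows.

\smallskip
We note two consequences. First, (\ref{hyp}) holds on $A$. Indeed, a jumping coset $C+\tau$ of degree $b-2$ has $\delta\geq8$, so no large component is $C$-invariant. Second, if $C=\Stab Z\neq0$, then its $j$-invariant is transcendental over an algebraic closure $\Bbbk$ of the field of moduli of $(B,L)$. Otherwise we could glue $B$ to a generic elliptic curve, and get a counterexample of larger transcendence degree.

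We now show that all essential cosets $C+\tau$ on $A$ are points. Let $Z,Z',j,\psi$ be as in Proposition \ref{local}. Let $\PP$ be a pure sheaf carrying $\psi$, with support $W\in\{Z,Z'\}$.

\smallskip
\emph{Step 3: $j\neq b-3$.} Otherwise $\pi(W)$ is one of the divisors $T$ of Proposition \ref{bound}. As in Lemma \ref{kunneth}, $W=Z_1+T_1$, with $Z_1\subset B$ of dimension $b-3$ and $T_1\subset C$ a prime divisor. So $W$ is large. By Step 2, $E=\Stab T_1$ has dimension $e\leq1$, and degree $2$ if $e=1$. Let $C_1$ be its complement in $C$, of dimension $k$ and degree $\delta_1\geq\delta/2^e$. Write $\Th\equiv\ell+\ell_E+\ell_1$, according to the factors $B$, $E$ and $C_1$. Put
$$\gamma=\ell^{\,b-3}\ell_E^e\,\ell_1^{k-1},\qquad\rho=(T\cdot\ell_E^e\ell_1^{k-1})/(\ell_E^e\ell_1^k).$$
Three general first derivatives of $\theta$ cut on $\Th$ twice the large components, plus a polar variety. The polar variety has positive intersection with $\gamma$, because the Gauss map is generically finite. Since $\Th^4\gamma=4\,\ell^b\ell_E^e\ell_1^k$, we get
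\begin{equation}\label{ineq}
\nu\rho<2\delta.
\end{equation}

Write $T_1=E+T_2$, with $T_2\subset C_1$ prime and ample, and put $\chi=h^0(T_2)$. For general $x\in Z_1$, either $\theta$ or one of its first derivatives gives a nonzero section on $x+C$. So $\ell_1-mT_2$ is effective on $C_1$ for $m=1$, and for $m=2$ if $x$ is not a base point of $|L|$. In particular $\chi\leq\delta_1/m^k$. At most $\chi$ translations preserve $T_2$, so the preimage of $T$ in $C_1$ contains at least $\delta_1^2/\chi$ translates of $T_2$. By the Hodge index inequality,
$$\rho\geq\frac{\delta_1^2}\chi\Big(\frac\chi{\delta_1}\Big)^{1/k}\geq m^{k-1}\delta_1.$$
Comparing with (\ref{ineq}) and Proposition \ref{bound} leaves only $e=1$, $b=3$. Then $k\geq2$, since $W$ is not a coset by Step 1. The base locus of $|L|$ is finite by Proposition \ref{rank}. It is $K$-invariant and $\delta^2>6\delta=L^3$, so it is empty. Hence we may take $m=2$. Then $\rho\geq\delta$, which contradicts (\ref{ineq}).

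\smallskip
So if $C\ne0$, then $C=\Stab Z$ is an elliptic curve of degree $2$. Moreover $j=d-1\geq1$, and Lemma \ref{kunneth} applies. Assume that this is the case.

\smallskip
\emph{Step 4: $W$ dominates $A/B$.} Otherwise $W=Z'$ lies in a coset of $B$ and has dimension $j$, and $\PP\ot\La_a=\omega_{\tilde W}$. By (\ref{star}), all $j$-forms on $\tilde W$ are constant. Also $\Stab W=0$, because $\varpi(W)=\varpi(\tau-Z)$. By (\ref{eigen}), no nonzero translation preserves $W$. So $\{z'\}$ is the only component of $F$ associated with $W$: two such points would differ by a constant translation.

Consider any other component of $F$ with the same $j$, with data $a_1,t_1,\psi_1$. The restrictions of $t$ and $t_1$ to $B$ are proportional, as both are determined by the tangent space of $\varpi(Z)$ at $\varpi(z)$. So $H^j(\PP\ot\La_{a_1})=t_1\cup H^0(\PP\ot\La_{a_1})$. By (\ref{star}), $\psi_1$ vanishes on this space. Let $\gamma_x\in H^j(S,\Th_y)$ be the class of a general point $x\in W$. Proposition \ref{local}(3) gives
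$$\theta(z-y)\,\gamma_x={\rm const}\cdot\theta(x+y-z-z')\,\gamma_{z'}.$$
Let $z$ move in $z+C$, which keeps $z'$ fixed. For general $y$, we can choose $z$ so that the right side vanishes and $\theta(z-y)\ne0$. Hence $\gamma_x=0$ for general $y$. This is false, since $\psi(\partial(\gamma_x\theta_{a-y}))\ne0$.

\smallskip
\emph{Step 5: conclusion.} Thus $W=Z_1+C$, with $Z_1$ defined over $\Bbbk$. Up to a flat twist, the sheaf $\QQ$ of Lemma \ref{kunneth} comes from the local system of rulings on a general curve $x+C$. This local system is pulled back under the double cover $C\to|L|=\mathbb P^1$. On $\mathbb P^1$ it ramifies at an even number of points, all defined over $\Bbbk$. None of them is a branch point of $C$, because the branch points form one $K$-orbit and determine its $j$-invariant. So $\deg\QQ$ equals this even number. It is positive, hence at least $2=\deg L'$.

We may therefore take $q=0$ in Lemma \ref{kunneth}. For general $y$ in a coset of $B$, we get a class $h$ coming from $H^{d-1}(\PP(\Th_y))$ with $\partial h\neq0$. By Step 2, there is a large component $Z_2$ which is not $C$-invariant. Let $z_2\in Z_2$ be general. As $\Th$ contains no coset of $B$, we have $\theta_y(z_2)\neq0$, and so $\kappa_{z_2}(\partial h)\neq0$. By Proposition \ref{local}(3), $\PP$ carries the form $\psi_2$ of an essential coset $C_2+\tau_2$ for $Z_2$, with $C_2=\Stab Z_2\neq C$ elliptic.

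Since ${\rm Hom}(C,B)=0$, we have $C_2\subset B$ and $C\subset B_2$. For general $a\in C_2+\tau_2$, the group $H^{d-1}(\PP\ot\La_a)$ is nonzero. By the K\"unneth formula, the $P_u$ with $u\in C_2$ are then trivial on $\tilde Z_1$. Hence $W$ lies in a fiber of $\pi_2$.

Decompose $H^d(\II\ot\La_a)=H^0(R^d\pi_{2*}(\II\ot\La_a))$ by strict support, into a part supported at points and a part supported on the whole curve $A/B_2$. By Theorem \ref{gv}(2), the pure sheaves lying in fibers of $\pi_2$ map to the first part, and the others map to the second. So $\psi_2$ is nonzero on the first part. By (H2) and Proposition \ref{local}(1), that part is spanned by classes $t\cup\partial\sigma$, where $\sigma$ is a section of a pure sheaf lying in a fiber. By (\ref{star}), one of these sheaves carries $\psi_2$ and is supported on $Z_2$ or $Z_2'$. This contradicts Step 4, applied to $Z_2$.

So all essential cosets on $A$ are points. By Steps 1 and 2, Theorem \ref{surface} applies. By Proposition \ref{tau}, either $A$ has a vanishing theta constant or it is a Jacobian. This contradiction completes the proof.
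\end{proof}

\begin{thebibliography}{MeP}
\bibitem[AM]{AM} A. Andreotti and A. Mayer, \emph{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa 21 (1967).
\bibitem[Be]{Be} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. 41 (1977).
\bibitem[BL]{BL} C. Birkenhake and H. Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.
\bibitem[Ch]{Ch} Y. Chen, \emph{Generic vanishing subschemes of codimension three}, arXiv:2609.15391.
\bibitem[De]{De} O. Debarre, \emph{Sur les vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier en codimension 3}, Duke Math. J. 57 (1988).
\bibitem[DM]{DM} B. Dirks and M. Musta\c t\u a, \emph{Minimal exponents of hyperplane sections: a conjecture of Teissier}, J. Eur. Math. Soc. 25 (2023).
\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).
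\bibitem[GL]{GL} M. Green and R. Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991).
\bibitem[GH]{GH} S. Grushevsky and K. Hulek, \emph{Geometry of theta divisors --- a survey}, arXiv:1204.2734.
\bibitem[GS]{GS} S. Grushevsky and A. Shatsila, \emph{The $\Gamma_{00}$ conjecture and hyperelliptic Jacobians}, arXiv:2612.06158.
\bibitem[Ha]{Ha} C. Hacon, \emph{A derived category approach to generic vanishing}, J. Reine Angew. Math. 575 (2004).
\bibitem[HJ]{HJ} S. Huang and Z. Jiang, \emph{GV-subschemes and hyperelliptic Jacobians}, arXiv:2611.15799.
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I, II}, Ann. of Math. 123, 124 (1986).
\bibitem[LP]{LP} R. Lazarsfeld and M. Popa, \emph{Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds}, Invent. Math. 182 (2010).
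\bibitem[MeP]{MeP} F. Meng and M. Popa, \emph{Generic vanishing and singularities of theta divisors}, arXiv:2611.24361.
\bibitem[Mu]{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).
\bibitem[MP1]{MP1} M. Musta\c t\u a and M. Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. 262 (2019).
\bibitem[MP2]{MP2} M. Musta\c t\u a and M. Popa, \emph{Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension}, Forum Math. Pi 10 (2022).
\bibitem[Ol]{Ol} S. Olano, \emph{Weighted Hodge ideals of reduced divisors}, Forum Math. Sigma 11 (2023).
\bibitem[PP1]{PP1} G. Pareschi and M. Popa, \emph{Regularity on abelian varieties I}, J. Amer. Math. Soc. 16 (2003).
\bibitem[PP2]{PP2} G. Pareschi and M. Popa, \emph{Generic vanishing and minimal cohomology classes on abelian varieties}, Math. Ann. 340 (2008).
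\bibitem[PPS]{PPS} G. Pareschi, M. Popa and C. Schnell, \emph{Hodge modules on complex tori and generic vanishing for compact K\"ahler manifolds}, Geom. Topol. 21 (2017).
\bibitem[PS]{PS} M. Popa and C. Schnell, \emph{Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma 1 (2013).
\bibitem[Sa]{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990); \emph{On Koll\'ar's conjecture}, Proc. Sympos. Pure Math. 52 (1991).
\bibitem[Sc]{Sc} S. Schreieder, \emph{Decomposable theta divisors and generic vanishing}, Int. Math. Res. Not. (2017).
\bibitem[Si]{Si} C. Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).
\end{thebibliography}
\end{document}
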